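\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\HD}{HD}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ve}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\mc}{\mathcal}
\newcommand{\T}{\mathbf{T}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[Hausdorff dimension at Feigenbaum points]{On the Hausdorff dimension of quadratic Julia sets at Feigenbaum points close to $-2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37F35, Secondary 37F25, 37F44}
\keywords{Hausdorff dimension, Julia sets, renormalization, Feigenbaum points}

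\begin{abstract}
Let $d(\de)$ be the Hausdorff dimension of the Julia set of $z^2-2+\de$. For a large period $p$, consider the real period $p$-tupling cascade closest to the tip of the Mandelbrot set, with superattracting parameters $\de_N$ and Feigenbaum point $\de_\infty$.

We prove that $d(\de_N)$ increases to $d(\de_\infty)$, and that the difference is asymptotic to $A/N^2$. So the dimension is continuous along the cascade, with only a logarithmic modulus of continuity. The numbers $d(\de_\infty)$ and $A$ are universal: they do not change under small real perturbations of the family.

We also compute the dimension of these Feigenbaum Julia sets as $p\to\infty$. At $\de=\de_\infty$ it equals $1+\Omega\sqrt\de\,\big(\frac4{\sqrt\pi}\sqrt{\log(1/\de)}+1+o(1)\big)$, where $\Omega$ is Jaksztas's constant.
\end{abstract}

\maketitle

\section{Introduction}

For $\de\in\C$ let $\mc J_\de$ be the Julia set of
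$$f_\de(z)=z^2-2+\de,$$
and let $d(\de)=\HD(\mc J_\de)$. The parameter $\de=0$ is the tip of the Mandelbrot set, and $\mc J_0=[-2,2]$.

At hyperbolic parameters $d$ is real-analytic \cite{R}. At a boundary point of the Mandelbrot set it is discontinuous, unless it equals $2$ there \cite{Sh}. One therefore studies $d$ along natural ways of approaching such a point. This has been done for parabolic parameters \cite{Mc,HZ}, and for Misiurewicz and summable parameters \cite{RL,GS}. The most precise results concern the tip. Put
$$\Omega:=\sqrt{\frac23}\,\frac1{\pi\log2}.$$
L. Jaksztas \cite{J} found the asymptotics of the derivative of $d$ along every ray landing at $0$ from outside the Mandelbrot set. On the real line his result gives:

\medskip\noindent
\textbf{Theorem J.} \emph{If $\de\to0^-$, then $d(\de)=1-(\Omega+o(1))\sqrt{|\de|}$.}
\medskip

He conjectured that $\Omega$ is also the best constant in the lower bound for $\de>0$ obtained by N. Dobbs, J. Graczyk and N. Mihalache \cite{DGM1}. These authors have since confirmed the conjecture \cite{DGM2}:

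\medskip\noindent
\textbf{Theorem DGM.} \emph{The lower limit of $(d(\de)-1)/\sqrt\de$ as $\de\to0^+$ equals $\Omega$. It is attained along parameters for which the critical orbit does not return to a fixed neighborhood of $0$.}
\medskip

Much less is known at Feigenbaum points, that is, at infinitely renormalizable parameters with stationary combinatorics. C. McMullen \cite{Mc} proved that $d$ is continuous on the real interval from the cusp to the period doubling Feigenbaum point, with that point excluded. We know of no Feigenbaum point for which it has been decided whether the dimensions converge to the right value along the cascade. For the value itself there are inequalities \cite{AL2,DS,DGT}, and a limit theorem which we now recall.

For $p\ge3$ there is exactly one real $\de$ such that
\begin{equation}\label{eq:comb}
f_\de(0)<0=f_\de^p(0)<f_\de^{p-1}(0)<\dots<f_\de^2(0).
\end{equation}
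It is the center of the period $p$ copy of the Mandelbrot set closest to the tip. We denote it by $\de_{p,1}$. Tuning it with itself \cite{DH} gives superattracting parameters $\de_{p,N}$ of period $p^N$, which converge to a Feigenbaum point $\de_{p,\infty}$. A. Avila and M. Lyubich \cite{AL1} proved:

\medskip\noindent
\textbf{Theorem AL.} \emph{If $p\to\infty$, then $d(\de_{p,\infty})\to1$.}
\medskip

Our main result describes the dimension along these cascades.

\begin{thm}\label{thm:main}
For every sufficiently large $p$ the sequence $d(\de_{p,N})$ is strictly increasing, and there is $A_p>0$ such that
$$d(\de_{p,N})=d(\de_{p,\infty})-\frac{A_p}{N^2}+O\Big(\frac1{N^3}\Big),\qquad N\to\infty.$$
\end{thm}

By \cite{L}, $|\de_{p,N}-\de_{p,\infty}|$ is asymptotic to a geometric sequence. Hence
$$d(\de_{p,\infty})-d(\de_{p,N})\sim\frac{\mathrm{const}}{\log^2|\de_{p,N}-\de_{p,\infty}|}.$$
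In contrast with the square root laws above, $d$ is not H\"older along the cascade with any exponent.

To give the values, we need two definitions. Write
$$\gamma=\gamma_p:=\sqrt{\frac{8p\log2}{\pi}}\;2^{-p},$$
and let $\om_N$ be the smallest positive solution of
\begin{equation}\label{eq:omegaN}
8\cos\om\,\sin((N+1)\om)=\pi\sin(N\om).
\end{equation}

\begin{thm}\label{thm:values}
If $p\to\infty$, then $A_p\sim\pi^2\gamma_p/\log2$, and
\begin{align*}
d(\de_{p,\infty})&=1+\frac{2\gamma_p+2^{-p}}{\log2}+O\Big(\frac{2^{-p}}{\sqrt p}\Big),\\
d(\de_{p,\infty})-d(\de_{p,N})&=\frac{2\gamma_p}{\log2}\,(1-\cos\om_N)\,(1+o(1)),
\end{align*}
uniformly in $N\ge1$.
\end{thm}

We have $\cos\om_1=\sqrt\pi/4$, and we will see that $\de_{p,N}=\frac32\pi^24^{-p}(1+O(2^{-p}))$ for all $N\le\infty$. So we obtain:

\begin{cor}
If $p\to\infty$, then
\begin{align*}
d(\de)&=1+\Omega\sqrt\de\,\Big(\frac4{\sqrt\pi}\sqrt{\log(1/\de)}+1+o(1)\Big)&&\text{for }\de=\de_{p,\infty},\\
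d(\de)&=1+(\Omega+o(1))\sqrt{\de\log(1/\de)}&&\text{for }\de=\de_{p,1}.
\end{align*}
\end{cor}

Thus at these Feigenbaum points the square root law of Theorem DGM appears only as the second term.

Our last result is a universality theorem in the sense of Feigenbaum and Coullet--Tresser.

\begin{thm}\label{thm:univ}
Let $p$ be large. Let $\psi$ be holomorphic in the disk $|X|<2^{p/2}$, real on the real axis, and such that $|\psi|\le\frac122^{-3p/2}$. Then the quadratic-like family $z^2+c+z^4\psi(z^2)$ contains a cascade $c_N\to c_\infty$ of the same combinatorial type. Theorems \ref{thm:main} and \ref{thm:values} hold for it with the same constant $A_p$, and the dimension at $c_\infty$ is exactly $d(\de_{p,\infty})$.

In particular, the Julia sets of $f_{\de_{p,\infty}}$, of all its renormalizations, and of the renormalization fixed point have the same Hausdorff dimension.
\end{thm}

\noindent
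\textbf{Remark. Small periods.} The proofs need $p$ to be large, and they do not cover period doubling. We expect Theorem \ref{thm:main} to hold in that case too.
\medskip

The idea is to follow a backward orbit and to record which renormalization it is currently using. Viewing orbits as random walks between such levels goes back to \cite{BKNS}. For Feigenbaum maps this view appears in \cite{AL1,AL2,MSm}, and the recursive estimates of Poincar\'e series in \cite{AL1} are the closest earlier work.

On each level the map is close to $z^2-2$. For the exponent $1+s$, the total weight of orbits is multiplied at each step by about $1-s\log2+2^{-p}$. The term $2^{-p}$ is the one behind Theorem DGM. Passages between neighboring levels turn out to have weight $\gamma_p$. So at the critical exponent, $s\log2-2^{-p}$ should be close to the top eigenvalue of $u_n\mapsto\gamma_p(u_{n-1}+u_{n+1})$ on $N$ sites. Approximations in $p$ cannot detect $N^{-2}$, so this reduction has to be made exact. We write the Poincar\'e series as the Neumann series of a block tridiagonal operator (Section \ref{sec:levels}). Then we build sub- and supersolutions from exact oscillating eigenfunctions at the renormalization fixed point (Sections \ref{sec:fixed} and \ref{sec:proof}).

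Notation: $p$ is always large, and
$$\ve:=2^{-p},\qquad\eta:=\ve^{7/6}.$$
Unless stated otherwise, the constants in $O(\cdot)$, $\lesssim$, $\asymp$ are absolute. We write $O^*(a)$ for $O(p^Ca)$ with an absolute constant $C$.

\section{Poincar\'e series}

Let $f$ be a quadratic-like map, and let $w$ be a point of its range outside the filled-in Julia set. The \emph{Poincar\'e series} is
$$\Xi_t(w):=\sum_{j\ge0}\ \sum_{f^j(z)=w}|(f^j)'(z)|^{-t}.$$
Its \emph{critical exponent} is the infimum of those $t$ for which it converges.

\begin{prop}\label{prop:poincare}
Let $f$ be a real quadratic-like map. Suppose that $f$ is hyperbolic, or that it is infinitely renormalizable with the combinatorics of $f_{\de_{p,\infty}}$, where $p$ is large. Then the critical exponent is the Hausdorff dimension of the Julia set of $f$.
\end{prop}

\begin{proof}
In the hyperbolic case this is Bowen's formula, see \cite{Mc}. For infinitely renormalizable maps with bounded combinatorics and a priori bounds, it is proved in \cite{AL2} that the critical exponent equals the hyperbolic dimension, and that both equal the Hausdorff dimension if the Julia set has zero area. Our map has a priori bounds and is quasiconformally conjugate to $f_{\de_{p,\infty}}$ near the Julia set (Sullivan, see \cite{MS,L}). So the area is zero by Theorem AL.
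\end{proof}

\section{Inverse branches close to the fixed point}\label{sec:branches}

Let $\mc H$ be the Banach space of bounded holomorphic functions in the disk $|X|<\ve^{-1/2}$. We consider the maps
$$f(z)=f_{c,\psi}(z):=F(z^2),\qquad F(X):=c+X+X^2\psi(X),$$
where $\psi\in\mc H$ and $\|\psi\|<\ve^{3/2}$. In this section $|c+2|\le C_0\ve^{3/2}$, with an absolute constant $C_0$ to be fixed in Lemma \ref{lem:ren}.

The inverse $F^{-1}$ is defined for $|w|\le\ve^{-2/5}$, and
\begin{equation}\label{eq:Finv}
(F^{-1})'(w)=1+O\big(\ve^{3/2}(1+|w|)\big).
\end{equation}
The map $f$ has a fixed point $\beta=2+O(\ve^{3/2})$. A direct computation gives
\begin{equation}\label{eq:Delta}
\Delta:=-F^{-1}(-\beta)=\tfrac23(c+2)+O(\|\psi\|+|c+2|^2).
\end{equation}

We use the coordinates in which $z^2-2$ is piecewise affine:
$$w=2\sin x=2\cos\theta,\qquad\theta:=\frac\pi2-x.$$
Let
$$D:=\Big\{x\in\C:\ |\re x|\le\min\Big(\frac\pi2,\ 0.6+|\im x|\Big),\ \ |\im x|\le\frac13\log\frac1\ve\Big\},$$
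and let $D'$ be the $\frac1{20}$-neighborhood of $D$. The upper half of $D$ is convex. The set $D'$ stays at a definite distance from the segments $\pm[\pi/4,\pi/2]$. On $D'$ we have $|w|\lesssim\ve^{-1/3}$ and $1\lesssim|\theta|\lesssim p$.

\begin{lem}\label{lem:zeta}
There are holomorphic functions $\zeta_j$ on $D'$, depending holomorphically on $(c,\psi)$, such that $\zeta_0=2\sin x$ and $f(\pm\zeta_{j+1})=\zeta_j$. They satisfy
\begin{equation}\label{eq:zeta}
\beta-\zeta_j=\big(2-2\cos(2^{-j}\theta)\big)\,e^{O((j+1)\eta)}.
\end{equation}
For $m\ge2$, the function $X_m:=F^{-1}(-\zeta_{m-1})$ satisfies
\begin{equation}\label{eq:Xm}
X_m+\Delta=4\sin^2(2^{-m}\theta)\,e^{O(m\eta)}.
\end{equation}
\end{lem}

\begin{proof}
Put $\zeta_j^0=2\cos(2^{-j}\theta)$, so that $(\zeta^0_{j+1})^2=\zeta_j^0+2$. On $D'$ we have $|\zeta_0^0\pm2|\gtrsim1+|w|$. For $j\ge1$ we have $|\arg\zeta_j^0|\le\pi/2+0.1$, hence $|\zeta_j^0+2|\ge0.9\max(2,|\zeta_j^0|)$.

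Define $\zeta_{j+1}$ as the square root of $F^{-1}(\zeta_j)$ which is close to $\zeta^0_{j+1}$. Write $\zeta_j=\zeta_j^0(1+e_j)$. Then $e_0=0$, and \eqref{eq:Finv} gives $|e_{j+1}|\le0.6|e_j|+O(\eta)$. So $e_j=O(\eta)$ for all $j$.

Since $\beta^2-\zeta_{j+1}^2=F^{-1}(\beta)-F^{-1}(\zeta_j)$, we get
$$\beta-\zeta_{j+1}=\frac{\beta-\zeta_j}{\beta+\zeta_{j+1}}\,(1+O(\eta))=\frac{\beta-\zeta_j}{2+\zeta^0_{j+1}}\,(1+O(\eta)).$$
This proves \eqref{eq:zeta} by induction. Finally,
$$X_m+\Delta=F^{-1}(-\zeta_{m-1})-F^{-1}(-\beta)=(\beta-\zeta_{m-1})(1+O(\eta)),$$
which gives \eqref{eq:Xm}.
\end{proof}

\section{Renormalization}\label{sec:ren}

Renormalization fixed points of large period were constructed perturbatively in \cite{EEW}. We need some uniform estimates, so we give the argument.

\begin{lem}\label{lem:ren}
Let $\|\psi\|<\ve^{3/2}$ and $|c'|<4$. There are $c=\Gamma(\psi,c')$, $\la=\la(\psi,c')$ and $\psi'=\Psi(\psi,c')\in\mc H$, holomorphic in $(\psi,c')$ and real for real data, such that $|c+2|\le C_0\ve^{3/2}$ and $f=f_{c,\psi}$ satisfies
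$$Rf(z):=\la^{-1}f^p(\la z)=f_{c',\psi'}(z).$$
Moreover
\begin{equation}\label{eq:lambda}
\|\psi'\|\lesssim\ve^2,\qquad\Delta=\pi^2\ve^2(1+O^*(\eta)),\qquad\la=-2\pi\ve^2(1+O^*(\eta)).
\end{equation}
The preimages of a point $z$ under $Rf$ are $\pm\sqrt{X_p}/\la$, where $X_p$ is evaluated at $w=\la z$.
\end{lem}

\begin{proof}
Let $G(w)$ denote $X_p$ as a function of $w$, $|w|\le1$. Then $f^{p-1}(F(G(w)))=w$, and by \eqref{eq:Xm}
$$G(w)=-\Delta+4\ve^2\arccos^2(w/2)\,(1+O^*(\eta)).$$
So $G$ is univalent in a disk of fixed radius about $0$, and $G'(0)=-2\pi\ve^2(1+O^*(\eta))$.

By Rouch\'e's theorem, the equation $w=c'G'(w)$ has a unique solution $w_0=O(\ve^2)$ in this disk. By \eqref{eq:Delta}, $G(w_0)=-\frac23(c+2)+O(\ve^{3/2})$. For large $p$ the constant here does not depend on $C_0$. So, if $C_0$ is large, Rouch\'e's theorem gives a unique $c$ with $|c+2|<C_0\ve^{3/2}$ and $G(w_0)=0$. Uniqueness implies holomorphic dependence and reality.

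Put $\la=G'(w_0)$. The estimates of $\Delta$ and $\la$ follow. We have $f^p(z)=G^{-1}(z^2)$ near $0$, and $G^{-1}(\la v)=w_0+v+O(v^2)$ for $v$ in a disk of fixed radius. Hence $Rf(z)=c'+z^2+O(\la z^4)$ in a disk of radius $\asymp\ve^{-1}$.
\end{proof}

We call $f=f_{\Gamma(\xi),\psi}$ the \emph{admissible} map with \emph{data} $\xi=(\psi,c')$. We use the norm $\|\xi\|=\max(\ve^{-1/2}\|\psi\|,|c'|)$, and we let $\mc Q$ be the set of real data with $\|\psi\|\le\frac12\ve^{3/2}$ and $|c'|\le3$.

\begin{prop}\label{prop:cascade}
Let $\psi_0$ be real, $\|\psi_0\|\le\frac12\ve^{3/2}$, and let $1\le N\le\infty$. There is a unique sequence of admissible maps $f_n$, $0\le n<N$, with data $\xi_n=(\psi_n,c_{n+1})\in\mc Q$, such that $f_{n+1}=Rf_n$ for $n+1<N$, and $c_N=0$ if $N<\infty$. There is also an admissible map $f_*=Rf_*$ with data $\xi_*\in\mc Q$, and
\begin{equation}\label{eq:close}
\|\xi_n-\xi_*\|\le6\,\ve^{j(n)/3},\qquad j(n):=\min(n,N-1-n).
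\end{equation}
As $N\to\infty$, the map $f_0$ converges to the one corresponding to $N=\infty$.
\end{prop}

\begin{proof}
We have $\Gamma+2=O(\ve^{3/2})$ and $\Psi=O(\ve^2)$. By the Cauchy estimates, $\Gamma$ and $\ve^{-1/2}\Psi$ are Lipschitz on $\mc Q$ with constant $O(\ve^{1/2})\le\ve^{1/3}$. The conditions on the sequence read
$$\xi_n=(\Psi(\xi_{n-1}),\Gamma(\xi_{n+1})),$$
with the first coordinate replaced by $\psi_0$ for $n=0$, and the second by $0$ for $n=N-1$. So the sequence is the fixed point of a contraction of $\mc Q^N$ with the supremum metric. Similarly, $\xi_*$ is the fixed point of $(\Psi,\Gamma)$.

For $0<n<N-1$ we get $\|\xi_n-\xi_*\|\le\ve^{1/3}\max_\pm\|\xi_{n\pm1}-\xi_*\|$. Since $\mc Q$ has diameter $6$, this gives \eqref{eq:close}. The same argument compares the sequences for $N$ and for $\infty$, and there the inequality also holds for $n=0$.
\end{proof}

We have $f_n^j(0)=\zeta_{p-j}$, evaluated at $w_0$, for $2\le j\le p$. So each renormalization has the combinatorics \eqref{eq:comb}. A real superattracting parameter is determined by its kneading sequence \cite{MS}. Hence for $\psi_0=0$ we have $f_0=f_{\de_{p,N}}$, and \eqref{eq:Delta}, \eqref{eq:lambda} give $\de_{p,N}=\frac32\pi^2\ve^2(1+O(\ve))$. For other $\psi_0$, the maps $f_0$ form the cascade of Theorem \ref{thm:univ}.

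\section{Letters}\label{sec:letters}

Let $f$ be admissible. For $m\ge2$ define $\pm\phi_m$ by $2\sin\phi_m=\pm\sqrt{X_m}$, $|\re\phi_m|<\pi/2$. These are two inverse branches of $f^m$, written in the coordinate $x$. We call them the \emph{letters} of length $m$. The letters of length $p$ are called \emph{central}; by Lemma \ref{lem:ren} they are the inverse branches of $Rf$.

For $z^2-2$ the letters are $\pm2^{-m}\theta$. The correction is expressed by
$$q_m:=1-4^{m-p}\frac{\pi^2}{4\theta^2}.$$

\begin{lem}\label{lem:letters}
All letters map $D$ into $D$. In the $\frac1{40}$-neighborhood of $D$ the following estimates hold.
\begin{enumerate}
\item Let $m\ne p$, or let $m=p$ and $|x|\ge\frac1{20}$. Then
$$|q_m|\asymp1+4^{m-p}|\theta|^{-2},\qquad|\phi_m|\asymp2^{-m}|\theta|+\ve.$$
If $m>3p$, then $|\phi_m'|\le3^{-m}/\ve$. If $m\le3p$, then
$$\phi_m^2=4^{-m}\theta^2q_m\,(1+O^*(\eta)),\qquad|\phi_m'|=2^{-m}|q_m|^{-1/2}(1+O^*(\eta)).$$
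\item If $\ve^{1.9}\le|x|\le\frac14$, then $|\phi_p|\asymp\ve|x|^{1/2}$, and
$$|\phi_p'|=\frac{\ve}{|q_p|^{1/2}}\Big(1+O\Big(\ve+\frac{\ve^2}{|x|}\Big)\Big),\qquad
\Big|\frac{\phi_p'}{\phi_p}\Big|=\frac1{2|x|}\Big(1+O\Big(|x|+\frac{\ve^2}{|x|}\Big)\Big).$$
\end{enumerate}
\end{lem}

\begin{proof}
\emph{Step 1.} The function $\Lambda(X)=(\arcsin\sqrt X)^2$ is holomorphic off $[1,\infty)$, and $\phi_m^2=\Lambda(X_m/4)$. If $|\re\vartheta|\le1$ and $g,\kappa$ are small, then
$$\Lambda(e^g\sin^2\vartheta-\kappa)-\Lambda(-\kappa)=\vartheta^2\big(1+O(|g|+|\kappa|)\big).$$
Indeed, for $|\vartheta|\le2$ the left-hand side is a holomorphic function of $(\sin^2\vartheta,g,\kappa)$ that vanishes at $\vartheta=0$. For $|\vartheta|>2$, both $\sin\vartheta$ and $\cot\vartheta$ are bounded away from $0$.

For $m\le3p$ we apply this to \eqref{eq:Xm}, with $\vartheta=2^{-m}\theta$ and $\kappa=\Delta/4$. For $m>3p$ we use only that $\Lambda'=1+O(\ve^2)$ near $-\kappa$. In both cases we obtain, on $D'$,
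\begin{equation}\label{eq:phi}
\phi_m^2=4^{-m}\theta^2e^{O(m\eta)}-b^2,
\end{equation}
where $b^2=-\Lambda(-\Delta/4)=(\pi\ve/2)^2(1+O^*(\eta))$ is a constant. For $m\le3p$ the Cauchy estimates give
\begin{equation}\label{eq:phi'}
(\phi_m^2)'=-2\cdot4^{-m}\theta\,(1+O^*(\eta)).
\end{equation}

\emph{Step 2.} The zeros of $q_m$ are $\theta=\pm2^{m-p}\pi/2$. They lie at a definite distance from $D'$, except for the zero $x=0$ of $q_p$. This gives the estimate of $|q_m|$, and shows that the two terms in \eqref{eq:phi} do not cancel. The rest of (1) follows from \eqref{eq:phi}, \eqref{eq:phi'} and, for $m>3p$, from the Cauchy estimates.

The function $\phi_p^2$ vanishes at the point $x_0=O(\ve^2)$ corresponding to $w_0$. Integrating \eqref{eq:phi'} from $x_0$, we get
$$\phi_p^2=\ve^2\theta^2q_p\big(1+O^*(\eta)+O(\ve^2/|x|)\big),\qquad\theta^2q_p=x(x-\pi).$$
This proves (2).

\emph{Step 3.} For $x\in D$ the point $\vartheta=2^{-m}\theta$ satisfies $|\re\vartheta|\le\min(\pi/4,\,0.55+|\im\vartheta|)$ and $|\im\vartheta|\le\frac1{12}\log\frac1\ve$. If $m\le p/2$, then $\phi_m=\pm\vartheta+O^*(\ve)$. If $m>p/2$, then $\phi_m=O^*(\ve^{1/2})$. So $\pm\phi_m(D)\subset D$.
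\end{proof}

\section{Passages between levels}\label{sec:levels}

\subsection{Operators}
Let $\mc B$ be the space of complex-valued Lipschitz functions on $D$ such that $u(\bar x)=u(x)$, with the norm $\|u\|=\|u\|_\infty+\Lip u$. Because of this symmetry, $u(\arcsin(w/2))$ is single-valued and locally Lipschitz across the cuts of the arcsine.

Let $f$ be a real admissible map with scaling factor $\la$. Let $\la^-$ be the scaling factor of another real admissible map; it will be the one from the preceding level. We define
\begin{align*}
L_mu&:=|\phi_m'|^t\,\big(u(\phi_m)+u(-\phi_m)\big),&&L:=\textstyle\sum_{m\ge2}L_m,\\
\mc Eu&:=|e'|^t\,u\circ e,&&e(x):=\arcsin(\la^{-1}\sin x),\\
\mc Iu&:=\textstyle\sum_\zeta|\upsilon_\zeta'|^t\,u\circ\upsilon_\zeta,&&\upsilon_\zeta:=\arcsin(\la^-\zeta/2).
\end{align*}
In the last sum $\zeta$ runs over the functions
\begin{equation}\label{eq:incomplete}
\zeta_j\ \ (j\ge0),\qquad-\zeta_j\ \ (j\ge1),
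\end{equation}
which we call \emph{incomplete letters}. So $e$ passes to the coordinate of the next level, and $\upsilon_\zeta$ is an incomplete letter followed by the passage to the preceding level.

Fix a Lipschitz function $\chi$ of $|x|$, with values in $[0,1]$, equal to $1$ for $|x|\le\frac1{10}$ and to $0$ for $|x|\ge\frac15$. Put $r:=4\ve^2/\gamma$, and
\begin{gather*}
\mc N:=\sum_{m\ne p}L_m+(1-\chi)L_p,\qquad\mc A:=\mc N(1+\chi L_p+\chi L_p^2),\\
\mc D:=r\,\mc N\chi L_p^3\,\mc E,\qquad\mc U:=r^{-1}\mc I,\qquad\mc O:=\mc N\chi\sum_{j\ge3}L_p^j.
\end{gather*}

Let us check where the arguments of these operators lie. By Lemma \ref{lem:letters}(1), the letters in $\mc N$ take values with $|x|\gtrsim\ve$. If $\ve\lesssim|x|\le\frac14$, then by Lemma \ref{lem:letters}(2) the image $x_j$ of $x$ under $j\le3$ central letters satisfies
\begin{equation}\label{eq:xj}
|x_j|\asymp\ve^2\big(|x|/\ve^2\big)^{2^{-j}},\qquad\text{hence}\qquad\ve^{-1/8}\lesssim|2\sin e(x_3)|\lesssim\ve^{-1/4}.
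\end{equation}
So $\chi(x_j)=1$ for $j\ge1$, whereas $e(x_3)\in D$ and $\chi(e(x_3))=0$. Also $\chi\circ\upsilon_\zeta=1$.

\subsection{The Poincar\'e series as a Neumann series}
Let $(f_n)_{0\le n<N}$ be given by Proposition \ref{prop:cascade}, and let $\mc A_n,\mc D_n,\mc U_n$ be the operators of $f_n$. For a sequence $u=(u_n)_{0\le n<N}$ of functions put
$$(\T u)_n:=\mc A_nu_n+\mc D_nu_{n+1}+\mc U_nu_{n-1},$$
with two exceptions. For $n=0$ the last term is omitted. For $n=N-1<\infty$ the middle term is replaced by $\mc Ou_{N-1}$, where $\mc O$ is the operator of $f_{N-1}$. We write $\HD(f_0)$ for the dimension of the Julia set of $f_0$.

\begin{prop}\label{prop:criterion}
Let $t>1$, and let each $u_n$ be a bounded nonnegative function on $D$, symmetric under conjugation.
\begin{enumerate}
\item If $\T u\le u$ and $\inf_D(u_0-(\T u)_0)>0$, then $\HD(f_0)\le t$.
\item If $\T u\ge u$, $u_0>0$, and only finitely many $u_n$ are nonzero, then $\HD(f_0)\ge t$.
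\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1.} Consider a finite backward $f_n$-orbit of $2\sin x$, $x\in D$. It first runs through $\zeta_1,\zeta_2,\dots$. Then it either stops, or passes to some $-\zeta_{m-1}$ and stops, or makes one more step and completes a letter. Since letters preserve $D$, we can repeat this. So every backward orbit is, in a unique way, a string of letters followed by an incomplete letter.

In particular, at level $0$,
\begin{equation}\label{eq:S0}
S_0:=\sum_{j\ge0}L^jB=|2\cos x|^t\,\Xi_t(2\sin x),\qquad B:=\sum_\zeta|\zeta'|^t.
\end{equation}
By \eqref{eq:zeta}, $B$ is bounded and bounded away from $0$.

The strings of central letters of level $n$ are exactly the backward $f_{n+1}$-orbits. Splitting these orbits in the same way, we obtain
\begin{equation}\label{eq:runs}
\sum_{j\ge0}L_p^j\ \ \text{(level $n$)}\quad=\quad\mc E\sum_{j\ge0}L^j\,\mc I\ \ \text{($L$, $\mc I$ of level $n+1$)}
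\end{equation}
at every point $x$ with $e(x)\in D$.

\emph{Step 2.} We define series $S_n$, with values in $[0,\infty]$, by induction. Let $S_n^\circ$ be the sum of those terms of $S_n$ that do not begin with a central letter of level $n$. Put $S_{n+1}:=\sum_jL^j\mc IS_n^\circ$. With the convention $\mc IS^\circ_{-1}=B$, we have
$$S_n^\circ=\sum_{m\ne p}L_mS_n+\mc IS_{n-1}^\circ,\qquad S_n=S_n^\circ+L_pS_n=\sum_{j\ge0}L_p^jS_n^\circ.$$
By \eqref{eq:runs}, $S_n=\mc ES_{n+1}$ wherever $e(x)\in D$.

Let $K_n:=S_n^\circ+(1-\chi)L_pS_n$. Then $K_n=S_n^\circ$ where $\chi=1$, and $K_n=S_n$ where $\chi=0$. Hence
$$K_n=\mc NS_n+\mc IK_{n-1}.$$
By \eqref{eq:xj}, at the points where $\mc N$ evaluates $S_n$ we have
$$S_n=K_n+\chi L_pS_n=(1+\chi L_p+\chi L_p^2)K_n+\chi L_p^3\,\mc EK_{n+1}.$$
For $n=N-1$ we use $\chi\sum_{j\ge3}L_p^jK_n$ in place of the last term. So $k=(r^{-n}K_n)$ satisfies $k=\T k+\mathbf B$, where $\mathbf B=(B,0,0,\dots)$.

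All these identities only regroup terms indexed by finite backward orbits. Each of $\mc A$, $\mc D$, $\mc O$ uses up at least one step of the orbit, and $\mc U$ lowers the level. So a given orbit contributes nothing to $\T^jk$ for large $j$, and
$$k=\sum_{j\ge0}\T^j\mathbf B.$$

\emph{Step 3.} At $x=2i$ we have $\chi=0$, so $k_0(2i)$ is a positive multiple of $\Xi_t(2\sin2i)$.

In case (1), $\mathbf B\le C(u-\T u)$ for some $C$. So $k\le Cu$, and the Poincar\'e series converges.

In case (2), let $u_n=0$ for $n\ge M$. Since $\inf_D\mc U_n\one>0$, we have $u\le C\sum_{i<M}\T^i\mathbf B$ for some $C$. Thus $CMk\ge\sum_j\T^ju\ge\sum_ju$, and the series diverges. It remains to apply Proposition \ref{prop:poincare}.
\end{proof}

\section{Key estimates}\label{sec:key}

From now on
\begin{equation}\label{eq:t}
t=1+s,\qquad s\log2=\ve+\gamma y,\qquad y\in\C,\quad|y|\le10.
\end{equation}
So $s=O^*(\ve)$. Let $\nu$ be the normalized Lebesgue measure on $I=[-\pi/6,\pi/6]$, that is, on $\pi/3\le\theta\le2\pi/3$. Define
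\begin{align*}
P^0u&:=\sum_{m\ge2}2^{-m}\big(u(2^{-m}\theta)+u(-2^{-m}\theta)\big),\\
Pu&:=\sum_{2\le m<p}2^{-m}\big(u(\phi_m)+u(-\phi_m)\big)+4\ve\,u(0).
\end{align*}
The images of $I$ under the maps $\pm2^{-m}\theta$ tile $I$, so $\nu(P^0u)=\nu(u)$.

\begin{lem}\label{lem:P}
There is a probability measure $\Pi$ such that $\Pi(Pu)=\Pi(u)$ and
$$\|P^ju-\Pi(u)\|\lesssim p\,5^{-j}\|u\|.$$
Moreover, $\|Pu-P^0u\|_\infty$ and $|\Pi(u)-\nu(u)|$ are $O(\ve\Lip u)$.
\end{lem}

\begin{proof}
The operator $P$ is positive and $P\one=\one$. By Lemma \ref{lem:letters} and convexity of the upper half of $D$,
$$\Lip(Pu)\le\Big(2\sum_{m\ge2}4^{-m}+o(1)\Big)\Lip u\le\tfrac15\Lip u.$$
As $D$ has diameter $O(p)$, the first statement follows. For $m<p$ we have $\phi_m=\pm2^{-m}\theta(1+O(4^{m-p})+O^*(\eta))$, which gives the bound on $Pu-P^0u$. Finally,
$$\Pi(u)-\nu(u)=\sum_{j\ge0}\nu\big((P-P^0)P^ju\big)=O(\ve\Lip u).\qedhere$$
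\end{proof}

\begin{prop}\label{prop:key}
The operators $\mc A-P$, $\mc D$, $\mc U$ on $\mc B$ are holomorphic in $y$ and have norm $O^*(\ve^{2/3})$. Moreover, on $D$,
\begin{align}
\mc A\one&=1-3s\log2+O(\ve),&\nu(\mc A\one)&=1-3\gamma y+O^*(\eta),\label{eq:A}\\
\mc D\one&=2rp/|\theta|+O(r),&\nu(\mc D\one)&=3\gamma+O(\gamma/p),\label{eq:D}\\
\mc U\one&=\tfrac\pi2\gamma\,\Theta+O(\eta),&\nu(\mc U\one)&=3\gamma+O(\eta),\label{eq:U}
\end{align}
where $\Theta:=|\sin\theta|+2\sum_{j\ge1}2^{-j}|\sin(2^{-j}\theta)|$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:letters}(1) and \eqref{eq:zeta}, the complete and incomplete letters of length greater than $3p$ contribute $O(\ve^2)$ to the sums below. We ignore them. Each remaining branch $\phi$ satisfies $|\log|\phi'||\lesssim p$, so $|\phi'|^t=|\phi'|(1+O^*(\ve))$.

\emph{Step 1. The operator $\mc A$.} Put $\ell:=2\ve|q_p|^{-1/2}$. We expand $|\phi_m'|^s$ to first order in $s$, and use $\sum_{m\ge2}m2^{1-m}=3$. Lemma \ref{lem:letters}(1) then gives
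\begin{equation}\label{eq:N1}
\mc N\one=\sum_{m\ne p}2^{1-m}|q_m|^{-1/2}+(1-\chi)\ell-3s\log2+O^*(\eta).
\end{equation}
We have $|q_m|^{-1/2}=1+O(4^{m-p})$ for $m<p$, and $|q_m|\gtrsim1$ in the other terms. So $\mc N\one=1-3s\log2+O(\ve)$.

By Lemma \ref{lem:letters}(2), for $\ve\lesssim|x|\le\frac14$ we have
$$L_p\one=\ell\,(1+O^*(\ve))=O(\ve|x|^{-1/2}),\qquad L_p^2\one=O(\ve^{3/2}|x|^{-3/4}).$$
The letters in $\mc N$ satisfy $|\phi_m'|\lesssim2^{-m}\lesssim|\phi_m|$. Therefore the letters of length $m$ contribute $O(\ve2^{-m/2})$ to $\mc N\chi L_p\one$, and $\mc N\chi L_p^2\one=O(\ve^{3/2})$. This proves the first formula in \eqref{eq:A}.

On $I$, for $m\le p/2$, we have $\phi_m=\pm2^{-m}\theta(1+O(\ve))$ and $|\phi_m'|=2^{-m}(1+O(\ve))$. The lengths $m>p/2$ contribute $O(\ve^{5/4})$ to both $\mc N\chi L_p\one$ and $P^0(\chi\ell)$. Hence these two functions differ by $O(\ve^{5/4})$ on $I$, and
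$$\nu(\mc N\chi L_p\one)=\nu(\chi\ell)+O(\ve^{5/4}).$$
This supplies the part of the term $m=p$ which is missing in \eqref{eq:N1}. Substituting $\vartheta=2^{-m}\theta$ in the $m$-th term, we get
$$\nu\Big(\sum_{m\ge2}2^{1-m}|q_m|^{-1/2}\Big)=\frac6\pi\int_0^{\pi/6}\frac{\vartheta\,d\vartheta}{|\vartheta^2-(\pi\ve/2)^2|^{1/2}}=1+3\ve+O(\ve^2).$$
So $\nu(\mc A\one)=1+3\ve-3s\log2+O^*(\eta)$, and \eqref{eq:t} completes the proof of \eqref{eq:A}.

\emph{Step 2. The operator $\mc D$.} In the notation of \eqref{eq:xj}, Lemma \ref{lem:letters}(2) gives
\begin{equation}\label{eq:e'}
\Big|\frac{dx_3}{dx}\Big|=\frac{|x_3|}{8|x|}\big(1+O(|x|+\ve^{1/4})\big).\quad\text{Also}\quad|e'(x_3)|=\frac{1+O(\ve^{1/4})}{|x_3|}.
\end{equation}
There are eight points $x_3$, so $L_p^3\mc E\one=|x|^{-1}(1+O(|x|+\ve^{1/4}))$. By Lemma \ref{lem:letters}(1), the letters of length $m$ contribute
$$\frac{2\chi(\phi_m)}{|\theta|\,|q_m|}\big(1+O(|\phi_m|+\ve^{1/4})\big)$$
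to $r^{-1}\mc D\one$, with the additional factor $1-\chi$ if $m=p$.

We have $\chi(\phi_m)=1$ for all but $O(\log(2+|\theta|))$ values of $m$, and $\sum_m\chi(\phi_m)|\phi_m|=O(1)$. The terms with $m\ge p$ add up to $O(\log(2+|\theta|)/|\theta|)$. Hence $r^{-1}\mc D\one=2p/|\theta|+O(1)$. Since $\nu(1/\theta)=\frac3\pi\log2$, and $\frac6\pi rp\log2=3\gamma$, we obtain \eqref{eq:D}.

\emph{Step 3. The operator $\mc U$.} For $\zeta=\pm\zeta_j$, formulas \eqref{eq:zeta}, \eqref{eq:lambda} and the Cauchy estimates give
$$|\upsilon_\zeta'|=2\pi\ve^2\,2^{-j}|\sin(2^{-j}\theta)|\,(1+O^*(\eta)).$$
Since $2\pi\ve^2/r=\pi\gamma/2$ and $\Theta\lesssim\ve^{-1/3}$, the first formula in \eqref{eq:U} follows. The second one follows from
$$\nu(\Theta)=\frac3\pi\Big(\int_{\pi/3}^{2\pi/3}\sin\vartheta\,d\vartheta+2\int_0^{\pi/3}\sin\vartheta\,d\vartheta\Big)=\frac6\pi.$$

\emph{Step 4. The norms.} By Lemma \ref{lem:letters} and \eqref{eq:xj}, each branch $\phi$ in $\mc A$, $\mc D$, $\mc U$ extends holomorphically to a disk of fixed radius about any point where it is used. There it has bounded derivative. It is also injective, being an inverse branch of a holomorphic map. By Koebe's theorem, $\log|\phi'|$ has bounded gradient.

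So the norm of a sum over any family of these branches is bounded by a constant times the supremum of its total weight. Here the weight is computed with the exponent $\re t$, and the cutoffs are replaced by the indicators of their supports. By Steps 1--3, this bounds $\|\mc D\|$ by $O^*(\ve)$, $\|\mc U\|$ by $O^*(\ve^{2/3})$, and the norm of $\mc A-\sum_{m<p}L_m$ by $O(\ve)$.

For $m<p$, the harmonic function $\log(2^m|\phi_m'|)$ is $O(4^{m-p})+O^*(\eta)$ in the $\frac1{40}$-neighborhood of $D$. So its gradient on $D$ obeys the same bound, and $\|\sum_{m<p}L_m-P\|=O^*(\ve)$. All series converge uniformly in $y$, which gives holomorphy.
\end{proof}

The next lemma describes the last level of a finite cascade.

\begin{lem}\label{lem:end}
Let $f$ be real and admissible with $c'=0$, and let $\frac12\le y\le3$. Then
$$\mc O\one=\frac{\pi}{4y}\big(1+O(p^{-1/2})\big)\,\mc D\one\qquad\text{on }D.$$
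\end{lem}

\begin{proof}
Let $x_3$ be as in \eqref{eq:xj}, put $Z_0=2\la^{-1}\sin x_3$, and let $(Z_j)$ be a backward orbit of $Z_0$ under $Rf(Z)=Z^2(1+O(\ve^2Z^2))$. Then $|Z_j|=|Z_0|^{2^{-j}}(1+O(\ve))$, and
$$\Big|\frac{dZ_j}{dZ_0}\Big|=2^{-j}\,\frac{|Z_j|}{|Z_0|}\,e^{O(\ve+j\ve^2)}.$$
There are $2^j$ orbits of length $j$. We have $s\asymp\sqrt p\,\ve$, and $\sum_j(|Z_0|^{t2^{-j}}-1)\lesssim\ve^{-1/3}$. Therefore
$$\sum_{j\ge0}L_p^j\one(x_3)=|Z_0|^{-t}\sum_{j\ge0}2^{-js}|Z_0|^{t2^{-j}}e^{O(\ve+j\ve^2)}=\frac{|Z_0|^{-t}}{s\log2}\big(1+O(\ve^{1/2})\big).$$
By \eqref{eq:lambda} and \eqref{eq:e'}, $|Z_0|^{-t}=\pi\ve^2\,\mc E\one(x_3)(1+O(\ve^{1/4}))$. Applying the positive operator $\mc N\chi L_p^3$, we get
$$\mc O\one=\frac{\pi\ve^2}{r\,s\log2}\big(1+O(\ve^{1/4})\big)\mc D\one.$$
Finally, $\pi\ve^2/r=\pi\gamma/4$ and $s\log2=\gamma y(1+O(p^{-1/2}))$.
\end{proof}

\section{The renormalization fixed point}\label{sec:fixed}

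Let $\mc A_*,\mc D_*,\mc U_*$ be the operators of $f_*$, with $\la^-=\la$. For convenience we put $\mc U_0:=\mc U_*$. We will use the norm
$$\|u\|_\sharp:=\|u\|_\infty+\ve^{-1/2}\Lip u.$$

\begin{lem}\label{lem:compare}
Let $0\le y\le3$, and let $\mc X$ be one of $\mc A,\mc D,\mc U$. Then, for $0\le n<N$,
$$\|(\mc X_n-\mc X_*)u\|_\infty\lesssim\ve\,e^{-2j(n)}\|u\|_\sharp.$$
\end{lem}

\begin{proof}
By \eqref{eq:A}--\eqref{eq:U}, $(\mc X_n-\mc X_*)\one=O(\ve)$. The function $u-u(0)$ has norm $O(p\Lip u)$. So Lemma \ref{lem:P} and Proposition \ref{prop:key} show that $\mc X_n-\mc X_*$ maps it to a function of size $O^*(\ve^{2/3})\Lip u$. This gives the bound $O(\ve)\|u\|_\sharp$, which is enough for $j(n)\le20$.

For larger $j(n)$, note that Lemmas \ref{lem:zeta}, \ref{lem:ren} and \ref{lem:letters} hold for complex data. So, for fixed $x$, each branch and its derivative are holomorphic functions of the data in the $\ve/2$-neighborhood of $\mc Q$, and they obey the size bounds used in Proposition \ref{prop:key}. The function $u$, the cutoff, and $|\cdot|^t$ on bounded sets are Lipschitz. Hence the Cauchy estimates and \eqref{eq:close} give
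$$\|(\mc X_n-\mc X_*)u\|_\infty\le\ve^{-2}\max_{i=n-1,n}\|\xi_i-\xi_*\|\,\|u\|\le6\,\ve^{(j(n)-7)/3}\|u\|.$$
For $j(n)>20$ this is smaller than required.
\end{proof}

For $|\alpha|<4$ and $|y|<10$ consider the operator
$$T_{\alpha,y}:=\mc A_*+e^\alpha\mc D_*+e^{-\alpha}\mc U_*.$$
It describes the action of the fixed point operators on sequences of the form $e^{\alpha n}h$.

\begin{prop}\label{prop:eigen}
The operator $T_{\alpha,y}$ has an eigenvalue $\rho(\alpha,y)$ and an eigenfunction $h_{\alpha,y}$, holomorphic in $(\alpha,y)$ and real for real arguments, such that
\begin{equation}\label{eq:rho}
\rho(\alpha,y)=1+3\gamma\big(2\cosh\alpha-y+O(1/p)\big),\qquad\|h_{\alpha,y}-\one\|_\sharp\le\ve^{1/7}.
\end{equation}
There are even holomorphic functions $a(\om)$, $y(\om)$ in the disk $|\om|<2$, real for real $\om$, such that
\begin{equation}\label{eq:ay}
\rho\big(a(\om)\pm i\om,\,y(\om)\big)=1,\qquad a(\om)=O(1/p),\qquad y(\om)=2\cos\om+O(1/p).
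\end{equation}
\end{prop}

\begin{proof}
Write $T_{\alpha,y}=P+V$. By Proposition \ref{prop:key}, $\|V\|=O^*(\ve^{2/3})$. By Lemma \ref{lem:P}, the resolvent of $P$ is $O(p)$ on the circle $|z-1|=\frac12$, and $1$ is the only point of the spectrum inside it and is a simple eigenvalue. Analytic perturbation theory \cite[Chapter VII]{K} gives a simple eigenvalue $\rho$ and an eigenfunction $h$ with $\Pi(h)=1$ and $\|h-\one\|=O^*(\ve^{2/3})$. Then
$$\rho=1+\Pi(Vh)=1+\nu(V\one)+O^*(\ve^{4/3}),$$
and \eqref{eq:rho} follows from \eqref{eq:A}--\eqref{eq:U}.

Let $E(\alpha,y)$ denote the term $O(1/p)$ in \eqref{eq:rho}. Take the half-sum of the two equations in \eqref{eq:ay}, and their difference divided by $2i\om$. We get
$$2\cosh a\cos\om-y+E^+=0,\qquad2\sinh a\,\frac{\sin\om}\om+E^-=0.$$
For $|a|\le1$, $|y|\le9$, $|\om|<2$, the functions $E^\pm$ are holomorphic, even in $\om$, and $O(1/p)$ together with their derivatives. Since $\sin\om/\om$ is bounded away from $0$, the contraction principle gives a unique solution close to $(0,2\cos\om)$. Its symmetries follow from uniqueness.
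\end{proof}

Let $t(\om)$ be the exponent \eqref{eq:t} corresponding to $y=y(\om)$. The function $y(\om)-2\cos\om$ is even and $O(1/p)$. So the Cauchy estimates give
\begin{equation}\label{eq:t'}
t'(\om)=-\frac{2\gamma}{\log2}\,\sin\om\,(1+O(1/p)),\qquad0\le\om\le1.3.
\end{equation}
Note that the function $t(\om)$ depends only on $f_*$.

\section{Test functions and Proof of the main Theorems}\label{sec:proof}

We first look at the numbers $\om_N$. For $0\le\om\le1.3$ write
$$e^{i\om}-\frac\pi{8\cos\om}=\varrho(\om)e^{i\varphi(\om)},\qquad\varrho>0,\quad0\le\varphi<\pi.$$
Then $\varrho\asymp1$ and $\cot\varphi=(1-\frac\pi8)\cot\om-\frac\pi8\tan\om$. So $\varphi$ is smooth and increasing, and $\om\le\varphi(\om)\lesssim\om$. We have
\begin{equation}\label{eq:bdry}
\sin((N+1)\om)-\frac\pi{8\cos\om}\sin(N\om)=\varrho(\om)\sin\big(N\om+\varphi(\om)\big).
\end{equation}
Hence \eqref{eq:omegaN} means that $N\om_N+\varphi(\om_N)=\pi$. It follows that $\om_N\le\om_1<1.12$, and
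\begin{equation}\label{eq:gaps}
\om_N\asymp\frac1N,\qquad\om_N=\frac\pi N+O\Big(\frac1{N^2}\Big),\qquad\om_N-\om_{N+1}\asymp\frac1{N^2}.
\end{equation}

\begin{prop}\label{prop:final}
Put $\tau:=p^{-1/8}$, and let $f_0$ be as in Proposition \ref{prop:cascade}. If $N=\infty$, then $\HD(f_0)=t(0)$. If $N<\infty$, then
$$t\Big(\om_N+\frac\tau{N^2}\Big)\le\HD(f_0)\le t\Big(\om_N-\frac\tau{N^2}\Big).$$
\end{prop}

\begin{proof}
\emph{Step 1. Test functions.} Let $1\le M\le N$ and $0\le\om\le1.3$. Assume that
\begin{equation}\label{eq:M}
\om/3\le\pi-M\om\lesssim\om,\qquad\text{or else}\qquad M=\infty,\ \om=0.
\end{equation}
Take $a=a(\om)$, $y=y(\om)$, $t=t(\om)$, and write $h_\alpha=h_{\alpha,y}$. For $-1\le n\le M$ define
\begin{gather*}
v_n^\pm:=\frac{e^{an}}\om\im\big(e^{i\om(n+1\pm\tau^2)}h_{a+i\om}\big),\qquad
g_n:=e^{an}\big(e^{-n}h_{a-1}+e^{n-M}h_{a+1}\big),\\
u_n^\pm:=v_n^\pm\mp\tau^3g_n,\qquad\sigma_n^\pm:=\frac{\sin(\om(n+1\pm\tau^2))}\om.
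\end{gather*}
For $\om=0$ we take the limits of these expressions.

Since $h_a$ is real, \eqref{eq:rho} and the Cauchy estimates give $\|\im h_{a+i\om}\|_\sharp\lesssim\om\ve^{1/7}$. Therefore
\begin{equation}\label{eq:u}
\|e^{-an}u_n^\pm-\sigma_n^\pm\|_\sharp\lesssim\tau^3+\ve^{1/7}|\sigma_n^\pm|.
\end{equation}
By \eqref{eq:M}, $|\sigma_n^\pm|\lesssim1+\min(|n|,M-n)$. Also $\sigma_n^\pm\gtrsim1$ for $0\le n<M$, and $\pm\sigma_{-1}^\pm\asymp\tau^2$. So
\begin{equation}\label{eq:signs}
u_n^\pm>0\quad(0\le n<M),\qquad u^+_{-1}>0>u^-_{-1}.
\end{equation}

\emph{Step 2. The interior inequality.} The operators $\mc A_*,\mc D_*,\mc U_*$ are real. So \eqref{eq:ay} gives the exact equation
$$\mc A_*v_n^\pm+\mc D_*v_{n+1}^\pm+\mc U_*v_{n-1}^\pm=v_n^\pm.$$
Since $2\cosh1>3.08$, formula \eqref{eq:rho} gives $\rho(a\pm1,y)\ge1+3\gamma$. Hence
$$\mc A_*g_n+\mc D_*g_{n+1}+\mc U_*g_{n-1}-g_n\ge2\gamma\,W_n,\qquad W_n:=e^{an}(e^{-n}+e^{n-M}).$$

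Now replace the operators of $f_*$ by those of $f_n$, where $0\le n<M$. Put $i=\min(n,M-1-n)\le j(n)$. By Lemma \ref{lem:compare} and \eqref{eq:u}, the error on $u^\pm$ is
$$O\big(\ve\,e^{an}(1+i)e^{-2i}\big)=O(\ve W_n)=O(\gamma\tau^4W_n).$$
So, for $0\le n<M$,
\begin{equation}\label{eq:interior}
\pm\big(u_n^\pm-\mc A_nu_n^\pm-\mc D_nu_{n+1}^\pm-\mc U_nu_{n-1}^\pm\big)\ge\gamma\tau^3W_n.
\end{equation}
By \eqref{eq:signs}, this inequality remains true for $n=0$ when the term $\mc U_0u^\pm_{-1}$ is omitted.

\emph{Step 3. The case $N=\infty$.} Take $M=\infty$ and $\om=0$. By Step 2, the sequence $(u_n^+)_{n\ge0}$ satisfies Proposition \ref{prop:criterion}(1). So $\HD(f_0)\le t(0)$.

Next take $2\le M<\infty$ and $\om=\pi/(M+\frac12)$. Then $\sigma^-_M\le-\frac14$, so $u_M^-<0$. If we replace $u_n^-$ by $0$ for $n\ge M$, we get a sequence that satisfies Proposition \ref{prop:criterion}(2). Thus $\HD(f_0)\ge t(\om)$, and we let $M\to\infty$.

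\emph{Step 4. The case $N<\infty$.} Take $M=N$, and use $u^\pm$ with $\om=\om_N\mp\tau/N^2$. Then \eqref{eq:M} holds, because $\pi-N\om=\varphi(\om_N)\pm\tau/N$.

It remains to treat the last level. The numbers $\sigma^\pm_{N-1}$, $\sigma_N^\pm$ are bounded. We have $e^a=1+O(1/p)$, and $y=2\cos\om+O(1/p)\ge\frac12$. The operators $\mc D_{N-1}$ and $\mc O$ are positive. So \eqref{eq:u}, Lemma \ref{lem:end} and \eqref{eq:bdry} give
$$\mc D_{N-1}u_N^\pm-\mc Ou_{N-1}^\pm=e^{aN}\Big(\frac{\varrho(\om)}\om\sin\big(N\om+\varphi(\om)\big)+O(\tau^2)\Big)\mc D_{N-1}\one.$$
By the choice of $\om$, we have $\pm(\pi-N\om-\varphi(\om))\asymp\tau/N\asymp\tau\om$. So the bracket has the sign $\pm$.

Consequently, \eqref{eq:interior} remains true for $n=N-1$ when $\mc D_{N-1}u_N^\pm$ is replaced by $\mc Ou^\pm_{N-1}$. Therefore $u^+$ satisfies part (1) of Proposition \ref{prop:criterion}, and $u^-$ satisfies part (2).
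\end{proof}

\begin{proof}[\textbf{Proof of Theorems \ref{thm:main}, \ref{thm:values} and \ref{thm:univ}}]
Fix $\psi_0$ as in Proposition \ref{prop:cascade}, and let $d_N$ be the dimension $\HD(f_0)$ for a given $N\le\infty$. For $\psi_0=0$ we have $d_N=d(\de_{p,N})$.

By Proposition \ref{prop:final}, \eqref{eq:t} and \eqref{eq:ay},
$$d_\infty=t(0)=1+\frac{\ve+2\gamma+O(\gamma/p)}{\log2}.$$
This is the first formula of Theorem \ref{thm:values}. For finite $N$ we have $d_N=t(\tilde\om_N)$, where $|\tilde\om_N-\om_N|\le\tau/N^2$. Integrating \eqref{eq:t'}, we obtain the second formula:
$$d_\infty-d_N=\frac{2\gamma}{\log2}(1-\cos\om_N)(1+O(\tau)).$$

By \eqref{eq:gaps}, $\tilde\om_N$ is strictly decreasing when $p$ is large, and $\tilde\om_N=\pi/N+O(N^{-2})$. The function $t$ is analytic, even, and strictly decreasing on $[0,1.3]$. So $d_N$ is strictly increasing, and
$$d_\infty-d_N=\frac{A_p}{N^2}+O\Big(\frac1{N^3}\Big),\qquad A_p:=-\frac{\pi^2}2t''(0)=\frac{\pi^2\gamma}{\log2}(1+O(1/p)).$$
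This proves Theorems \ref{thm:main} and \ref{thm:values} for every $\psi_0$.

The numbers $t(0)$ and $A_p$ depend only on $f_*$, so they do not depend on $\psi_0$. Finally, $f_*$ and all renormalizations of $f_{\de_{p,\infty}}$ have $\|\psi\|\lesssim\ve^2$. By the uniqueness in Proposition \ref{prop:cascade}, each of them is the map $f_0$ for $N=\infty$ and a suitable $\psi_0$. This completes the proof of Theorem \ref{thm:univ}.
\end{proof}

\end{document}
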